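\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\title{Outliers of random unitary matrices in representations of very large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that two or more independent Haar distributed elements of $SU(N)$ have a uniform spectral gap in all nontrivial irreducible representations of dimension up to $\exp(N^{2-\epsilon})$, and a gap of order at least $1/\log N$ up to dimension $\exp(cN^2)$. The range previously known was $\exp(N^{1/3-\epsilon})$. The proof replaces the expansion in $1/N$ by differentiation along the group. It also gives strong asymptotic freeness up to dimension $\exp(o(\sqrt N))$, and in all exterior powers of degree $o(N)$.
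\end{abstract}
\maketitle

\section{Introduction}

Free probability describes the bulk of the spectrum of a polynomial in independent random matrices, but it does not see individual eigenvalues. For example, fix $d\geq2$ and let $U_1,\dots,U_d$ be independent Haar distributed elements of $SU(N)$. By Voiculescu's theorem \cite{V}, the eigenvalue distribution of $\frac1{2d}\sum_i(U_i+U_i^*)$ converges to Kesten's law \cite{K}, whose support is $[-\rho,\rho]$ with
$$\rho=\frac{\sqrt{2d-1}}{d}<1 .$$
A finite-rank perturbation can create an outlier at $1$ without changing this limit. Shlyakhtenko \cite{S} observed that such outliers are recorded by the $1/N$ correction to the limit law, and that this correction obeys freeness of type B. Almost sure results for polynomials followed in \cite{CHS,BBC}. In the other direction, control of the corrections in $1/N$ has become a principal way to prove that there are no outliers \cite{CGTV}, a fact first established for Gaussian and Haar matrices in \cite{HT,CM}.

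The question becomes much harder if the same matrices are viewed in a nontrivial irreducible representation $\pi$ of $SU(N)$, of dimension $D_\pi$. Put
$$A_\pi=\frac1{2d}\sum_{i=1}^d\big(\pi(U_i)+\pi(U_i)^*\big).$$
Fewer than $dN^2$ random parameters must now keep all $D_\pi$ eigenvalues away from $\pm1$. A bound $\|A_\pi\|\leq1-c$ on the components of $(\mathbb C^N\otimes\overline{\mathbb C^N})^{\otimes t}$ says that the $U_i$ form a quantum tensor product expander of order $t$. Hastings and Harrow \cite{HH} proved this for $t$ up to a small power of $N$ and asked whether any restriction on $t$ is needed. The Alon--Roichman argument \cite{AR} applies to any $\pi$, but needs about $\log D_\pi$ generators. For fixed $N$, a gap in all representations is known for dense subgroups with algebraic generators \cite{BG}, while the case of generic generators is a well-known problem \cite{GJS}.

For fixed $d$, the best result we know of is due to Chen, Garza-Vargas and van Handel, and improves on work of Bordenave--Collins \cite{BC} and Magee--de la Salle \cite{MS}. For $f$ in the group algebra of the free group $F_d$, write $\pi(f)$ for its value at $\pi(U_1),\dots,\pi(U_d)$ and $\|f\|_r$ for its norm in the regular representation.

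\begin{theorem*}\cite{CGV}
Let $\epsilon>0$ and $f\in\mathbb C[F_d]$. Then $\|\pi(f)\|\to\|f\|_r$ in probability as $N\to\infty$, uniformly over all nontrivial irreducible $\pi$ with $D_\pi\leq\exp(N^{1/3-\epsilon})$.
\end{theorem*}

To our knowledge, no bound on $\|A_\pi\|$ away from $1$ was available for general $\pi$ beyond this range. Our main result, Theorem~\ref{thm:main}, raises the exponent $1/3$ to $2$. It states that with probability tending to one, simultaneously for all nontrivial irreducible $\pi$,
$$\log D_\pi\leq N^{2-\epsilon}\quad\Longrightarrow\quad\|A_\pi\|\leq d^{-c\epsilon}.$$
Here $c>0$ is an absolute constant, and $\epsilon$ may be as small as a constant multiple of $1/\log N$. So two random unitaries form a tensor product expander of order $N^{2-\epsilon}$. They also have a uniform gap on the fermionic Fock space, and on spherical harmonics of degree up to $\exp(N^{1-\epsilon})$. On the way we extend the sharp theorem above to $D_\pi=\exp(o(\sqrt N))$, and to exterior powers of dimension $\exp(o(N))$ (Theorem~\ref{thm:sharp}). We do not obtain the sharp constant $\rho$ in the larger range, and we prove nothing about general representations of dimension beyond $\exp(cN^2)$.

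Expansions in $1/N$ are not suited to this range. To see one eigenvalue among $D_\pi$ requires words of length at least $\log D_\pi$, and the expected character of such a word involves far more than $N$ matrix entries. We therefore keep $N$ fixed and differentiate with respect to the $U_i$ instead. Pairing the derivative in $U_g$ with the Lie algebra action of $\pi$ gives an operator $M_g$ on matrix-valued functions of $U$. These operators satisfy, exactly, two relations enjoyed by the projections onto ``words beginning with $g$'' in $\ell^2(F_d)$, but they are neither positive nor bounded. We show that a vector on which they are bounded cannot be almost invariant.

We then manufacture such a vector from a hypothetical outlier. A Gibbs weight isolates the outlier at a cost of about $\log D_\pi$ in squared gradient. The operator $M_g$ sees only one of the $N^2-1$ directions of that gradient, and a short random walk makes this direction nearly uniform. So $M_g$ is bounded as long as $\log D_\pi$ is small compared with $N^2$.

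Several ingredients are borrowed. The proof of Lemma~\ref{lemma:haagerup} follows the proof of Haagerup's inequality \cite{H}, which was used for strong convergence in \cite{MS}. Lemma~\ref{lemma:relations}(ii) is a form of the Gauss law of lattice gauge theory, and Lemma~\ref{lemma:gibbs} uses the Duhamel two-point function of quantum statistical mechanics. Related in spirit are the approximate Cuntz relations for matrices of creation operators in \cite{S2}.

Section 2 introduces the operators $M_g$ and the criterion for a spectral gap. Section 3 proves the two theorems. Section 4 works out the consequences for tensor powers, for spheres, and for finite-rank perturbations.

\section{Derivatives along the group}

Throughout, $G=SU(N)$ with $N\geq3$, and $m=N^2-1$. We fix a basis $t_1,\dots,t_m$ of the traceless Hermitian matrices with $\Tr(t_\alpha t_\beta)=\delta_{\alpha\beta}$, and give $G$ the corresponding bi-invariant metric. For a nontrivial irreducible unitary representation $\pi$ on $V$, let $T$ be the complexified Lie algebra action and put $T_\alpha=T(t_\alpha)$, so that $\pi(e^{ist_\alpha})=e^{isT_\alpha}$.

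\subsection{Facts about representations}
Let $\lambda_1\geq\dots\geq\lambda_N$ be the highest weight of $\pi$, normalized to have sum zero. Define its \emph{width} and its \emph{number of boxes} by
$$\omega=\lambda_1-\lambda_N,\qquad k=\min_{a\in\mathbb R}\sum_j|\lambda_j-a| .$$
Then $\omega\leq k$, and $\pi$ occurs in a tensor product of $k$ copies of $\mathbb C^N$ and its conjugate. The Weyl dimension formula and the formula for the Casimir operator $\sum_\alpha T_\alpha^2=C\cdot1$ read (see \cite{Kn})
$$D=\prod_{i<j}\Big(1+\frac{\lambda_i-\lambda_j}{j-i}\Big),\qquad C=|\lambda|^2+2\langle\varrho,\lambda\rangle,\qquad 2\langle\varrho,\lambda\rangle=\sum_{i<j}(\lambda_i-\lambda_j),$$
where $\varrho$ is the half-sum of the positive roots. We attach the subscript $\pi$ to $\omega,k,D,C$ when $\pi$ varies.

\begin{lemma}\label{lemma:reps}
\begin{itemize}
\item[(i)] $k\leq2C/N$, $N\leq D\leq N^k$ and $D\geq(1+\omega/N)^{N-1}$.
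\item[(ii)] $\sum_\pi D_\pi^{-6}=O(N^{-2})$, the sum being over all nontrivial irreducible $\pi$.
\item[(iii)] Let $S_\alpha$ be the generators of a finite-dimensional unitary representation whose irreducible components have width at most $h$. Then
$$-1-\frac{2h}N\ \leq\ \frac1C\sum_\alpha S_\alpha\otimes T_\alpha\ \leq\ \frac{2h}N .$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $C\geq\frac12\sum_i\sum_j|\lambda_j-\lambda_i|\geq Nk/2$. There are at least $N$ distinct permutations of $\lambda$, and each is a weight, so $D\geq N$. The bound $D\leq N^k$ follows from the embedding in a tensor product. In Weyl's formula, the factor for $(1,N)$ is at least $1+\omega/N$, and so is the product of the factors for $(1,j)$ and $(j,N)$ when $1<j<N$.

(ii) Let $a_j=\lambda_j-\lambda_{j+1}$, and suppose that $r$ of these integers are nonzero. Weyl's formula gives $D\geq\prod(1+a_j)$. Counting permutations of $\lambda$ gives $D\geq N!/(N-r)!\geq(N/e)^r$. Hence $D^{-6}\leq\prod_{a_j>0}(e/N)^3(1+a_j)^{-3}$, and the sum is at most $(1+(e/N)^3)^{N-1}-1$.

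(iii) We may assume that $S$ is irreducible, with highest weight $\mu$. Each component of the tensor product has highest weight $\mu+\nu$ for some weight $\nu$ of $\pi$ \cite[Chapter IX]{Kn}. Comparing Casimir operators, $\sum S_\alpha\otimes T_\alpha$ acts on that component by
$$\langle\mu,\nu\rangle+\tfrac12\big(|\nu|^2+2\langle\varrho,\nu\rangle-C\big).$$
Now $\nu$ is a convex combination of permutations of $\lambda$, so the second term lies in $[-C,0]$. Also $\sum\mu_j=0$ and $|\mu_j|\leq h$, so $|\langle\mu,\nu\rangle|\leq hk\leq2hC/N$.
\end{proof}

\subsection{Definition of the operators $M_g$}
The letter $g$ ranges over the $2d$ generators of $F_d$ and their inverses, and $\bar g$ is the inverse of $g$. For $w\in F_d$ and $U\in G^d$, let $U_w$ be the value of $w$ at $U$, and write $\pi(w)=\pi(U_w)$. Let $R(w)$ be the real orthogonal matrix of $\Ad U_w$, so that
\begin{equation}\label{eq:R}
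U_wt_\beta U_w^*=\sum_\alpha R_{\alpha\beta}(w)t_\alpha,\qquad T_\alpha\pi(w)=\pi(w)\sum_\beta R_{\alpha\beta}(w)T_\beta .
\end{equation}

We work in $L^2(G^d;\End V)$, with norm $\|\psi\|^2=\mathbb E\Tr\psi^*\psi$. The operators $\pi(w)$ and $T_\alpha$ act on it by left multiplication. Let $J_{g,\alpha}$ be $-i$ times the derivative at $s=0$ along the flow which replaces $U_g$ by $e^{ist_\alpha}U_g$, and hence $U_{\bar g}$ by $U_{\bar g}e^{-ist_\alpha}$. Then
\begin{equation}\label{eq:J}
[J_{g,\alpha},\pi(g)]=T_\alpha\pi(g),\qquad[J_{g,\alpha},\pi(\bar g)]=-\pi(\bar g)T_\alpha,\qquad J_{\bar g,\beta}=-\sum_\alpha R_{\alpha\beta}(g)J_{g,\alpha}.
\end{equation}
In particular $\sum_\alpha\|J_{g,\alpha}\psi\|^2\leq\|\nabla\psi\|^2$ for each $g$, where $\nabla$ is the gradient on $G^d$. Define
$$M_g=\frac1C\sum_\alpha T_\alpha J_{g,\alpha}.$$
This is a symmetric operator on Lipschitz functions. We call $\psi$ \emph{equivariant} if $\psi(hUh^{-1})=\pi(h)\psi(U)\pi(h)^*$ for all $h\in G$, and \emph{positive} if its values are positive semidefinite.

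\begin{lemma}\label{lemma:relations}
\begin{itemize}
\item[(i)] $M_g\pi(g)=\pi(g)(1-M_{\bar g})$.
\item[(ii)] If $\varphi$ is Lipschitz, equivariant and positive, then $\sum_g\langle\varphi,M_g\varphi\rangle\leq\|\varphi\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:R} and \eqref{eq:J},
$$M_g\pi(g)=\pi(g)+\frac1C\,\pi(g)\sum_{\alpha,\beta}R_{\alpha\beta}(g)T_\beta J_{g,\alpha}=\pi(g)(1-M_{\bar g}).$$
For (ii), note that $\sum_gJ_{g,\alpha}$ generates simultaneous conjugation of the $U_i$. Equivariance therefore gives $\sum_gJ_{g,\alpha}\varphi=[T_\alpha,\varphi]$, and
$$\sum_g\langle\varphi,M_g\varphi\rangle=\|\varphi\|^2-\frac1C\sum_\alpha\mathbb E\Tr(\varphi T_\alpha\varphi T_\alpha).$$
The traces on the right are nonnegative because $\varphi\geq0$.
\end{proof}

\subsection{A criterion for a spectral gap}
The next lemma converts a bound on $M_g\varphi$ into a bound on $A=A_\pi$. Its first inequality is useful for large $d$, and its second for small $d$.

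\begin{lemma}\label{lemma:criterion}
Let $\varphi$ be a Lipschitz, equivariant, positive unit vector. Put $x=|\langle\varphi,A\varphi\rangle|$ and $M=\max_g\|M_g\varphi\|$. Then
$$x\leq2M\qquad\text{and}\qquad(1+2M)\sqrt{2(1-x)}\geq\tfrac12 .$$
\end{lemma}

\begin{proof}
Since $\pi(g)=M_g\pi(g)+\pi(g)M_{\bar g}$, we have $|\langle\varphi,\pi(g)\varphi\rangle|\leq2M$. This is the first inequality.

For the second, let $s$ be the sign of $\langle\varphi,A\varphi\rangle$ and put $\varphi_g=s\,\pi(\bar g)\varphi$. The average of $\|\varphi_g-\varphi\|^2$ over $g$ is $2(1-x)$. By Lemma~\ref{lemma:relations}(i),
$$\langle\varphi_g,M_{\bar g}\varphi_g\rangle=1-\langle\varphi,M_g\varphi\rangle,\qquad\|M_{\bar g}\varphi_g\|\leq1+M .$$
It follows that
\begin{align*}
1-\langle\varphi,M_g\varphi\rangle-\langle\varphi,M_{\bar g}\varphi\rangle&=\langle\varphi_g-\varphi,M_{\bar g}\varphi_g\rangle+\langle M_{\bar g}\varphi,\varphi_g-\varphi\rangle\\
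&\leq(1+2M)\|\varphi_g-\varphi\| .
\end{align*}
Now average over $g$. By Lemma~\ref{lemma:relations}(ii), the average of the left side is at least $1-1/d\geq1/2$.
\end{proof}

\section{Absence of outliers for random unitary matrices}

We treat two classes of representations. For narrow ones, the $M_g$ are almost positive on all the vectors that matter, and we get the sharp bound. For all others we use Lemma~\ref{lemma:criterion}, after two technical lemmas. The main result is stated and proved in \S\ref{sec:main}.

\subsection{Narrow representations}
Decompose $L^2(G^d)$ by the Peter--Weyl theorem. Let $\mathcal P_n$ be the sum of the components whose $d$ highest weights have total width at most $n\omega$, tensored with $\End V$. Widths are subadditive under tensor products and invariant under duality. Hence $\pi(g)\mathcal P_n\subset\mathcal P_{n+1}$, and each $M_g$ preserves $\mathcal P_n$.

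For each $g$, the operators $-J_{g,\alpha}$ generate a representation of $G$, and these $2d$ representations commute. On $\mathcal P_n$, each of them has components of width at most $n\omega$, and their product has components of width at most $2n\omega$. Lemma~\ref{lemma:reps}(iii) gives
\begin{equation}\label{eq:almostpositive}
M_g\geq-\frac{2n\omega}N,\qquad\sum_gM_g\leq1+\frac{4n\omega}N\qquad\text{on }\mathcal P_n .
\end{equation}

\begin{lemma}\label{lemma:haagerup}
Let $\xi\in\mathcal P_n$ be a unit vector, and suppose that $\eta=(n+L)\omega/N\leq1$. Then
$$\Big(\sum_{|w|=L}|\langle\xi,\pi(w)\xi\rangle|^2\Big)^{1/2}\leq L+1+O(\sqrt\eta),$$
with an implied constant depending only on $d$ and $L$.
\end{lemma}

\begin{proof}
All vectors below lie in $\mathcal P_{n+L}$, where \eqref{eq:almostpositive} holds with errors $O(\eta)$. Put $b(e)=1$. For a reduced word $u=u'g$ of length at most $L$, put
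$$b(u)=\langle\pi(u')^*\xi,M_g\pi(u')^*\xi\rangle=\langle\pi(u)^*\xi,(1-M_{\bar g})\pi(u)^*\xi\rangle .$$
By \eqref{eq:almostpositive}, $b(u)\geq-O(\eta)$ and $\sum_{h\neq\bar g}b(uh)\leq b(u)+O(\eta)$. Likewise $\sum_hb(h)\leq1+O(\eta)$. Thus $\sum_{|u|=j}|b(u)|\leq1+O(\eta)$ for $j\leq L$.

Let $w=g_1\cdots g_L$ be reduced, and write $u_j=g_1\cdots g_j$ and $v_j=g_{j+1}\cdots g_L$. Put $Y_j=1-M_{\bar g_j}-M_{g_{j+1}}$, omitting the undefined term when $j=0$ or $j=L$. By Lemma~\ref{lemma:relations}(i), the sum $\sum_{j=0}^L\pi(u_j)Y_j\pi(u_j)^*$ telescopes to $1$. Therefore
$$\langle\xi,\pi(w)\xi\rangle=\sum_{j=0}^L\langle\pi(u_j)^*\xi,Y_j\pi(v_j)\xi\rangle .$$
Since $\bar g_j\neq g_{j+1}$, the following hold up to errors $O(\eta)$:
$$Y_j\geq0,\qquad Y_j\leq1-M_{\bar g_j},\qquad Y_j\leq1-M_{g_{j+1}}.$$
By the Cauchy--Schwarz inequality, the $j$-th term is at most $|b(u_j)|^{1/2}|b(v_j^{-1})|^{1/2}+O(\sqrt\eta)$ in absolute value. As a function of $w$, this has $\ell^2$ norm at most $1+O(\sqrt\eta)$.
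\end{proof}

\begin{theorem}\label{thm:sharp}
Let $f\in\mathbb C[F_d]$ and $\delta>0$. There is $c=c(f,\delta)>0$ such that, with probability $1-O(N^{-2})$, every nontrivial irreducible $\pi$ with $\omega_\pi\log D_\pi\leq cN$ satisfies
$$\|\pi(f)\|\leq\|f\|_r+\delta .$$
Consequently, given $\epsilon_N\to0$, almost surely $\|\pi(f)\|\to\|f\|_r$ for every $f$, uniformly over all nontrivial irreducible $\pi$ with $\omega_\pi\log D_\pi\leq\epsilon_NN$.
\end{theorem}

The condition holds when $\log D_\pi=o(\sqrt N)$, since then $\omega_\pi=O(\log D_\pi)$ by Lemma~\ref{lemma:reps}(i). It also holds for $\Lambda^k\mathbb C^N$ with $1\leq k=o(N)$, since then $\omega_\pi=1$.

\begin{proof}
Passing to $f^*f$, we may assume that $f$ is self-adjoint. Suppose that it is supported on words of length at most $q$. Choose $j$ with $(2jq+2)^{1/j}\|f\|_r\leq\|f\|_r+\delta/2$. Then choose $\eta_0\in(0,1]$ so that the error in Lemma~\ref{lemma:haagerup} is at most $1$ whenever $L\leq2jq$ and $\eta\leq\eta_0$.

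Suppose that $(n+2jq)\omega/N\leq\eta_0$, and let $\xi\in\mathcal P_n$ be a unit vector. By Jensen's inequality and the lemma,
$$\|\pi(f)\xi\|^{2j}\leq\langle\xi,\pi(f^{2j})\xi\rangle\leq\sum_{L=0}^{2jq}(L+2)\,\|f^{2j}\|_{\ell^2}\leq(2jq+2)^2\|f\|_r^{2j}.$$
So $\pi(f)$ has norm at most $\|f\|_r+\delta/2$ on $\mathcal P_n$. Apply this $p$ times, starting from the constant function $1\in\mathcal P_0$. We get
$$\mathbb E\Tr\pi(f)^{2p}\leq D\,(\|f\|_r+\delta/2)^{2p}\qquad\text{if }(p+2j)q\omega\leq\eta_0N .$$
Take $p=\lceil a\log D\rceil$ with $a=a(f,\delta)$ large, which is allowed if $c$ is small. By Markov's inequality, $\|\pi(f)\|>\|f\|_r+\delta$ has probability at most $D^{-6}$. Lemma~\ref{lemma:reps}(ii) gives the first assertion.

By the Borel--Cantelli lemma, the asymptotic upper bound holds almost surely for all $f$ with rational coefficients, and hence for all $f$. Along any sequence of admissible $\pi$ with $N\to\infty$, an ultralimit of $\|\pi(f)\|$ is therefore a nonzero $C^*$-seminorm dominated by $\|f\|_r$. It equals $\|f\|_r$ because $C^*_r(F_d)$ is simple \cite{P}.
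\end{proof}

\subsection{General representations}\label{sec:general}
Let $\theta(U)$ be the largest value of $\|A_\tau\|$ over the nontrivial irreducible components $\tau$ of $(\mathbb C^N\otimes\overline{\mathbb C^N})^{\otimes2}$. These include $\Ad$ and the nontrivial components of $\Ad\otimes\Ad$. The function $\theta$ is $4$-Lipschitz and invariant under conjugation. Put
$$\sigma=d^{-1/6},\qquad\sigma_0=(\rho+\sigma)/2 .$$
Since $2d-1<d^{5/3}$, we have $\rho<\sigma_0<\sigma$. By Theorem~\ref{thm:sharp} and Kesten's theorem,
\begin{equation}\label{eq:theta}
\mathbb P(\theta\leq\sigma_0)=1-O(N^{-2}).
\end{equation}

Write $\hat T_\alpha=T_\alpha/\sqrt C$, so that $\sum\hat T_\alpha^2=1$. For $X\in\End V$ put $\Phi(X)=\sum_\alpha\hat T_\alpha X\hat T_\alpha$. The following lemma is deterministic, and its vectors may be taken in $V$ or in $\End V$.

\begin{lemma}\label{lemma:average}
Assume that $\theta(U)\leq\sigma$, and let $j\geq0$.
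\begin{itemize}
\item[(i)] For any vectors $\xi_1,\dots,\xi_m$,
$$\Big\|\sum_\alpha\hat T_\alpha A^j\xi_\alpha\Big\|^2\leq\Big(\frac1m+\sqrt m\,\sigma^j\Big)\sum_\alpha\|\xi_\alpha\|^2 .$$
\item[(ii)] If $C\geq N^{5/4}$ and $N$ is large, then $\Phi(A^j)$ and $\Phi(A^j\pi(g))$ have norm at most $5\sigma^{j/2}+2N^{-1/16}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ be the position of the simple random walk on $F_d$ after $j$ steps, multiplied on the right by $g$ when we treat $A^j\pi(g)$. Write $\mathbb E_w$ for the average over $w$, and $R=R(w)$. The invariant vectors of $\Ad\otimes\Ad$ form a line, so
\begin{equation}\label{eq:RR}
\mathbb E_w[R_{\alpha\beta}R_{\gamma\delta}]=\frac1m\delta_{\alpha\gamma}\delta_{\beta\delta}+B_{\alpha\gamma,\beta\delta},
\end{equation}
where $B$ is an operator on $\mathbb C^m\otimes\mathbb C^m$ of norm at most $\sigma^j$.

(i) Let $\|\xi\|^2=\sum\|\xi_\alpha\|^2$. By convexity and \eqref{eq:R}, the left side is at most
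$$\mathbb E_w\Big\|\sum_{\alpha,\beta}R_{\alpha\beta}\hat T_\beta\xi_\alpha\Big\|^2=\frac{\|\xi\|^2}m+\sum_{\alpha,\gamma}\Big\langle\xi_\alpha,\sum_{\beta,\delta}B_{\alpha\gamma,\beta\delta}\hat T_\beta\hat T_\delta\xi_\gamma\Big\rangle .$$
We have $\sum_{\beta,\delta}\|\hat T_\beta\hat T_\delta\xi_\gamma\|^2=\|\xi_\gamma\|^2$. So for fixed $\gamma$ the sum over $\alpha$ is at most $\sigma^j\|\xi\|\|\xi_\gamma\|$. Finally, $\sum_\gamma\|\xi_\gamma\|\leq\sqrt m\,\|\xi\|$.

(ii) By \eqref{eq:R}, $\Phi(\pi(w))=\pi(w)Z_w$ with $Z_w=\sum R_{\alpha\beta}\hat T_\beta\hat T_\alpha$. By convexity it suffices to bound $\mathbb E_w\|Z_w\xi\|^2$ for a unit vector $\xi$.

We first compare $Z_w$ with its adjoint. The identity $\sum t_\alpha Xt_\alpha=\Tr X-X/N$ gives
$$Z_w-Z_w^*=\frac1C\,T\Big(\sum_\alpha[U_w^*t_\alpha U_w,t_\alpha]\Big)=\frac1C\,T\big((\Tr U_w)U_w^*-(\Tr U_w^*)U_w\big).$$
For traceless $Y$ we have $\|T(Y)\|\leq k\|Y\|$. By Lemma~\ref{lemma:reps}(i), it follows that $\|Z_w-Z_w^*\|\leq4|\Tr U_w|/N$. Since $\|Z_w\xi\|^2=\langle\xi,Z_w^2\xi\rangle+\langle(Z_w-Z_w^*)\xi,Z_w\xi\rangle$, we obtain
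\begin{equation}\label{eq:Z}
\|Z_w\xi\|^2\leq2\operatorname{Re}\langle\xi,Z_w^2\xi\rangle+16N^{-2}|\Tr U_w|^2 .
\end{equation}
Moreover $|\Tr U_w|^2=1+\Tr R$, whose average is at most $1+m\sigma^j$.

Next, exchange the two middle factors in $Z_w^2$:
\begin{align*}
\langle\xi,Z_w^2\xi\rangle&=\sum R_{\alpha\beta}R_{\gamma\delta}\langle\hat T_\delta\hat T_\beta\xi,\hat T_\alpha\hat T_\gamma\xi\rangle\\
&\qquad+\sum_{\alpha,\delta}\Big\langle\sum_\beta R_{\alpha\beta}\hat T_\beta\xi,\ [\hat T_\alpha,\hat T_\delta]\sum_\gamma R_{\gamma\delta}\hat T_\gamma\xi\Big\rangle .
\end{align*}
By \eqref{eq:RR}, the average of the first sum has modulus at most $1/m+\sigma^j$. The second sum is a matrix coefficient, between unit vectors, of the block matrix $([\hat T_\alpha,\hat T_\delta])_{\alpha,\delta}$. Up to sign this matrix is $C^{-1}\sum_\alpha S_\alpha\otimes T_\alpha$, where the $S_\alpha$ generate the adjoint representation and $\sum S_\alpha^2=2N$. By the Cauchy--Schwarz inequality its norm is at most $\sqrt{2N/C}\leq\sqrt2\,N^{-1/8}$.

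Inserting these bounds in \eqref{eq:Z} gives $\mathbb E_w\|Z_w\xi\|^2\leq18\sigma^j+4N^{-1/8}$ for large $N$.
\end{proof}

From now on, $K$ denotes positive constants that do not depend on $N$ or $\pi$. The next lemma turns an outlier, even an unlikely one, into a vector with a small gradient. It is essential that the bound is linear in $\beta$ in its main term.

\begin{lemma}\label{lemma:gibbs}
Let $H=\pm A$ and $0<x_0<x_1\leq1$, and put $\beta=11\log D/(x_1-x_0)$. Suppose that
$$\mathbb P\big(\theta\leq\sigma_0\text{ and $H$ has an eigenvalue}\geq x_1\big)\geq D^{-6}.$$
Then there is a Lipschitz, equivariant, positive unit vector $\psi$, whose values commute with $H$, such that
\begin{itemize}
\item[(a)] $\psi$ and $\nabla\psi$ vanish where $\theta>\sigma$;
\item[(b)] $\|1_{\{H<x_0\}}\psi\|\leq N^{-2}$;
\item[(c)] $\|\nabla\psi\|^2\leq\beta C+K\beta^2$, where $K$ depends only on $d$.
\end{itemize}
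\end{lemma}

\begin{proof}
Let $\chi$ be $(\sigma-\theta)/(\sigma-\sigma_0)$ truncated to $[0,1]$. Put
$$W=\chi^{2\beta},\qquad\Psi=We^{\beta H/2},\qquad Z=\Tr e^{\beta H},\qquad\psi=\Psi/\|\Psi\| .$$
Then (a) is clear. By hypothesis $\|\Psi\|^2=\mathbb E\,W^2Z\geq D^{-6}e^{\beta x_1}$, while $\|1_{\{H<x_0\}}\Psi\|^2\leq De^{\beta x_0}$. The ratio is at most $D^{-4}\leq N^{-4}$, which gives (b).

For (c) we first bound the cost of the cutoff. Distinguishing the cases $\chi\geq1/2$ and $\chi<1/2$, and using $Z\leq De^\beta$ and $\beta\geq11\log D$, we get
\begin{equation}\label{eq:cutoff}
\mathbb E|\nabla W|^2Z\leq K\beta^2\,\mathbb E\chi^{4\beta-2}Z\leq K\beta^2\big(4\|\Psi\|^2+2^{2-4\beta}De^\beta\big)\leq5K\beta^2\|\Psi\|^2 .
\end{equation}

Let $\partial$ range over an orthonormal basis of right-invariant vector fields on $G^d$, and let $\Delta=\sum\partial^2$. Put
$$Q=\beta^2\sum_\partial\int_0^1\Tr\big(e^{u\beta H}\,\partial H\,e^{(1-u)\beta H}\,\partial H\big)\,du .$$
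Duhamel's formula $\partial e^{\beta H/2}=\frac\beta2\int_0^1e^{u\beta H/2}\,\partial H\,e^{(1-u)\beta H/2}\,du$ and convexity give
$$\sum_\partial\Tr\big(\partial e^{\beta H/2}\big)^2\leq Q/4,\qquad\text{and hence}\qquad|\nabla Z|^2\leq ZQ .$$
Since $\Delta H=-CH$ and $\|H\|\leq1$,
$$Q=\Delta Z+\beta C\Tr(e^{\beta H}H)\leq\Delta Z+\beta CZ .$$
Multiply by $W^2$ and integrate by parts:
\begin{align*}
\mathbb E\,W^2Q&\leq\beta C\|\Psi\|^2+2\,\mathbb E\,W|\nabla W|\sqrt{ZQ}\\
&\leq\beta C\|\Psi\|^2+\tfrac12\mathbb E\,W^2Q+2\,\mathbb E|\nabla W|^2Z .
\end{align*}
Consequently
$$\|\nabla\Psi\|^2\leq\tfrac12\mathbb E\,W^2Q+2\,\mathbb E|\nabla W|^2Z\leq\beta C\|\Psi\|^2+4\,\mathbb E|\nabla W|^2Z .$$
Together with \eqref{eq:cutoff}, this proves (c).
\end{proof}

\subsection{The spectral gap}\label{sec:main}
For a nontrivial irreducible $\pi$, define $\epsilon_\pi$ by
$$\log D_\pi=N^{2-\epsilon_\pi}.$$
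Note that $\epsilon_\pi\leq2$, because $D_\pi\geq N$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$, and for each $d\geq2$ a constant $c_d>0$, such that the following holds. Let $U_1,\dots,U_d$ be independent Haar distributed elements of $SU(N)$. With probability $1-O_d(N^{-2})$, every nontrivial irreducible representation $\pi$ with $\log D_\pi\leq c_dN^2$ satisfies
$$\Big\|\frac1{2d}\sum_{i=1}^d\big(\pi(U_i)+\pi(U_i)^*\big)\Big\|\leq d^{-c\,\epsilon_\pi}.$$
\end{theorem}

\begin{proof}
We take $c\leq1/2000$ and $c_d\leq1/e$, and fix their values below. The choice of $c_d$ will depend on $c$, but not conversely. The constants $K$ may depend on $d$ and $c$, but not on $c_d$. We assume throughout that $N$ is large in terms of $d$.

If $C_\pi<N^{5/4}$, then $\omega_\pi\log D_\pi\leq4N^{1/2}\log N$ by Lemma~\ref{lemma:reps}(i). Theorem~\ref{thm:sharp} then gives $\|A_\pi\|\leq\sigma\leq d^{-c\epsilon_\pi}$ for all such $\pi$, with the required probability. By \eqref{eq:theta} and Lemma~\ref{lemma:reps}(ii), it remains to show that
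\begin{equation}\label{eq:goal}
\mathbb P\big(\theta\leq\sigma_0\text{ and }\|A_\pi\|>d^{-c\epsilon_\pi}\big)\leq2D_\pi^{-6}
\end{equation}
whenever $C_\pi\geq N^{5/4}$ and $\log D_\pi\leq c_dN^2$.

Suppose that \eqref{eq:goal} fails for some $\pi$, and write $\epsilon=\epsilon_\pi\geq1/\log N$. Put $x_1=d^{-c\epsilon}$ and $x_0=x_1^2$, so that $x_0\geq d^{-1/24}$. Then Lemma~\ref{lemma:gibbs} applies to $H=A$ or to $H=-A$. Let $\psi$ be the vector it provides. Since $x_1-x_0\geq\epsilon/K$, we have
$$\beta\leq K\epsilon^{-1}N^{2-\epsilon}.$$
Also $\log D\leq2C\log N/N$, so $\beta=o(C)$. Hence $\|\nabla\psi\|^2\leq2\beta C$.

\emph{The test vector.} Let $L$ be the least even integer with $\sigma^L\leq m^{-3/2}$. Then $L\leq18\log N/\log d+2$, and
\begin{equation}\label{eq:L}
x_0^{-L}\leq d\,N^{36c\epsilon}\leq d\,N^{1/20}.
\end{equation}
Put $\varphi=A^L\psi/\|A^L\psi\|$. This is a Lipschitz, equivariant, positive unit vector. Split $\psi$ into its parts on $\{H\geq x_0\}$ and $\{H<x_0\}$. By Lemma~\ref{lemma:gibbs}(b) and \eqref{eq:L},
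\begin{gather}
\|A^L\psi\|\geq\tfrac12x_0^L,\qquad\|A^{L-j}\psi\|\leq2x_0^{-j}\|A^L\psi\|\quad(0\leq j\leq L),\label{eq:powers}\\
x:=|\langle\varphi,A\varphi\rangle|\geq x_0-8N^{-2}.\label{eq:x}
\end{gather}

\emph{The bound on $M_g\varphi$.} By \eqref{eq:J}, $[J_{g,\alpha},A]=\frac1{2d}(T_\alpha\pi(g)-\pi(\bar g)T_\alpha)$. The Leibniz rule gives
\begin{align*}
M_gA^L\psi&=\frac1{2d}\sum_{j=0}^{L-1}\Big(\Phi(A^j)\pi(g)-\Phi\big(A^j\pi(\bar g)\big)\Big)A^{L-1-j}\psi\\
&\qquad+\frac1{\sqrt C}\sum_\alpha\hat T_\alpha A^LJ_{g,\alpha}\psi .
\end{align*}
By Lemma~\ref{lemma:gibbs}(a), we may apply Lemma~\ref{lemma:average} at each $U$ where these terms are nonzero.

Divide by $\|A^L\psi\|$. By Lemma~\ref{lemma:average}(ii), \eqref{eq:L} and \eqref{eq:powers}, the first sum contributes at most
$$\frac2d\sum_{j=0}^{L-1}\big(5\sigma^{j/2}+2N^{-1/16}\big)x_0^{-j-1}\leq\frac{10}{d(x_0-\sqrt\sigma)}+o(1)\leq\kappa_d,$$
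where
$$\kappa_d=\frac{11}{d\,(d^{-1/24}-d^{-1/12})}.$$
Note that $\kappa_d=O(d^{-23/24})$, so that $\kappa=\sup_{d\geq2}\kappa_d$ is an absolute constant.

By Lemma~\ref{lemma:average}(i) and the choice of $L$, the second sum contributes at most
$$2x_0^{-L}\,C^{-1/2}\sqrt{2/m}\,\|\nabla\psi\|\leq4x_0^{-L}\sqrt{\beta/m}\leq K\epsilon^{-1/2}N^{-\epsilon/3}\leq Kc_d^{1/3}\epsilon^{-1/2}.$$
In the last step we used $N^{-\epsilon}=N^{-2}\log D\leq c_d$. Now put $y=1-x_0$, and note that $\epsilon/K\leq y\leq2c\epsilon\log d$. We can therefore choose $c_d$ so small that
\begin{equation}\label{eq:M}
M=\max_g\|M_g\varphi\|\leq\kappa_d+\frac1{16d\sqrt y}.
\end{equation}

\emph{The contradiction.} Since $y\geq1/(K\log N)$, \eqref{eq:x} gives $1-x\leq2y$. The second inequality of Lemma~\ref{lemma:criterion} and \eqref{eq:M} yield
$$\tfrac12\leq2(1+2\kappa)\sqrt y+\tfrac18 .$$
So $y\geq y_*$ for an absolute constant $y_*>0$. The first inequality of Lemma~\ref{lemma:criterion} now yields
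$$d^{-1/24}\leq x_0\leq2\kappa_d+\frac1{8d\sqrt{y_*}}+8N^{-2}.$$
For large $N$ this forces $d\leq d_*$, where $d_*\geq2$ is an absolute constant. But then
$$y_*\leq y\leq4c\log d_*,$$
which is false if we choose $c<y_*/(4\log d_*)$. This proves \eqref{eq:goal}.
\end{proof}

Inequality \eqref{eq:goal} identifies the source of outliers near $\pm1$. Except with probability $2D_\pi^{-6}$, such an outlier in a large representation occurs only if there is already an outlier in $(\mathbb C^N\otimes\overline{\mathbb C^N})^{\otimes2}$.

\section{Some examples: tensor powers, spheres and finite-rank perturbations}

In this section $c$ and $c_d$ are the constants of Theorem~\ref{thm:main}.

\subsection{Tensor product expanders}
For $U\in U(N)$ write $U^{(t)}=U^{\otimes t}\otimes\overline U^{\otimes t}$. Let $E_t=\int U^{(t)}dU$ be the projection onto the invariant vectors.

\begin{corollary}
For each $d\geq2$ there is $c_d'>0$ with the following property. If $U_1,\dots,U_d$ are independent Haar unitaries, then with probability $1-O_d(N^{-2})$, for all $1\leq t\leq c_d'N^2$,
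$$\Big\|\frac1{2d}\sum_{i=1}^d\big(U_i^{(t)}+(U_i^{(t)})^*\big)-E_t\Big\|\leq d^{-\frac c2\cdot\frac{\log(N^2/t)}{\log N}}.$$
\end{corollary}

\begin{proof}
Scalar factors cancel in $U^{(t)}$, so we may work in $SU(N)$. Let $\pi$ be an irreducible component. Its $D_\pi^2$ matrix coefficients are linearly independent polynomials of bidegree $(t,t)$ in the entries of $U$ and $\overline U$. Hence $D_\pi\leq\binom{N^2+t}{t}$. With $z=t/N^2$ small enough,
$$\log D_\pi\leq N^2z\log\big(e(1+1/z)\big)\leq N^2\sqrt z .$$
Now apply Theorem~\ref{thm:main}.
\end{proof}

The gap is thus bounded below for $t\leq N^{2-\epsilon}$, and is at least of order $1/\log N$ for $t\leq c'_dN^2$. If $t=o(\sqrt{N/\log N})$, then Theorem~\ref{thm:sharp} applies and the norm converges to the optimal value $\rho$.

\subsection{Spheres and fermions}
The restrictions to the unit sphere of $\mathbb C^N$ of the polynomials of degree at most $n$ in $z$ and $\bar z$ form a space of dimension at most $(n+1)^{2N}$. Only the constants in it are invariant. So if $\epsilon>0$ is fixed and $2\log(n+1)\leq N^{1-\epsilon}$, the averaging operator has norm at most $d^{-c\epsilon}$ on all such polynomials of mean zero, with probability tending to one.

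The exterior algebra of $\mathbb C^N$ has dimension $2^N$. Hence, with probability tending to one, $\|A_\pi\|\leq d^{-c}$ for $\pi=\Lambda^k\mathbb C^N$ and all $0<k<N$ simultaneously.

\subsection{Finite-rank perturbations}
Finally we return to the setting of \cite{S}. Fix $N_0\geq1$. For each $i$, choose $h_i\in SU(N)$ as a measurable function of the first $N_0$ columns of $U_i$, so that $h_iU_ie_j=e_j$ for $j\leq N_0$ and $h_i-1$ has rank at most $2N_0$. Then $U_i'=h_iU_i$ is a finite-rank perturbation of $U_i$. By invariance of Haar measure, the $U'_i$ are independent and Haar distributed in $SU(N-N_0)$.

Let $A'_\pi$ be the averaging operator of the $U'_i$. Restricting $\pi$ to $SU(N-N_0)$ and applying Theorem~\ref{thm:main} to each nontrivial component gives the following.

\begin{corollary}
Fix $\epsilon\in(0,2)$. With probability tending to one, the following holds for every $\pi$ with $\log D_\pi\leq(N-N_0)^{2-\epsilon}$. The operator $A'_\pi$ is the identity on the vectors invariant under $SU(N-N_0)$, and all of its other eigenvalues lie in $[-d^{-c\epsilon},d^{-c\epsilon}]$.
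\end{corollary}

For instance, in $\operatorname{Sym}^k\mathbb C^N$ with $k\leq\exp(N^{1-2\epsilon})$, the perturbation creates an outlier at $1$ of multiplicity exactly $\binom{k+N_0-1}{k}$, and no other eigenvalue outside this interval. These perturbed tuples have $\theta=1$. They show that the cutoff on $\theta$ in Lemma~\ref{lemma:gibbs} excludes a real source of outliers.

\end{document}
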